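\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathbb I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\edge}{\mathrm{edge}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Ran}{Ran}

\title{A blow-up approach to the spectrum of the Neumann--Poincar\'e operator on singular and degenerating domains}
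\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the essential spectrum of the Neumann--Poincar\'e operator, in the energy space, for every subset of $\R^d$ with porous boundary. This class contains all Lipschitz domains, as well as cusps, snowflakes and self-similar chains. Between the trivial values $\pm\frac12$, the essential spectrum is the closure of the union of the spectra of the blow-up limits of the set. We then prove a Szeg\H o limit theorem which assumes no symmetry: along a uniformly porous family, the eigenvalue distribution converges whenever the distribution of the rescaled shapes does. It follows that every semialgebraic family $\Omega_\eps$ of smooth domains has a density of states. Its non-zero spectrum splits into finitely many zones, in each of which the eigenvalue count is asymptotic to a multiple of $\eps^{-a}|\log\eps|^b$, with $a$ rational and $b$ an integer. For corners and cones rounded at scale $\eps$ we obtain a logarithmic law which is independent of the rounding, answering a question of Ruiz. For rounded polyhedra in $\R^3$ we obtain an edge law of order $\eps^{-1}$ and, outside the spectrum of the edges, a logarithmic vertex law.
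\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Problem formulation}\label{subsec:problem}

\paragraph{The Neumann--Poincar\'e operator.}
Let $d\ge2$ and let $G$ be the fundamental solution with $\Delta G=\delta$. On the boundary $\Gamma$ of a bounded Lipschitz open set $\Omega\subset\R^d$, the Neumann--Poincar\'e operator is
\[
K^*_\Gamma\varphi(x):=\mathrm{p.v.}\int_\Gamma \nu_x\cdot\nabla G(x-y)\,\varphi(y)\,d\sigma(y).
\]
It is self-adjoint on the mean-zero energy space $H^{-1/2}_0(\Gamma)$, and its spectrum there consists of the quasi-static plasmon resonances of $\Omega$.

\paragraph{Functional setting.}
We need a form of this operator that survives limits of domains. Let $P$ be the orthogonal projection of $L^2:=L^2(\R^d;\C^d)$ onto the gradient fields, that is, the Fourier multiplier $P(\xi)=\xi\xi^\top/|\xi|^2$. For any measurable $E\subset\R^d$ put
\[
\cK_E:=\tfrac12I-P\chi_EP,\qquad \II:=\bigl(-\tfrac12,\tfrac12\bigr),
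\]
\[
\sigma(E):=\sigma(\cK_E)\cap\II,\qquad \sigma_\ess(E):=\sigma_\ess(\cK_E)\cap\II .
\]
This is Poincar\'e's variational form of the problem \cite{KPS}. For bounded Lipschitz $\Omega$, the spectral parts of $\cK_\Omega$ and $K^*_\Gamma$ in $\II$ are unitarily equivalent (Section~\ref{sec:prelim}).

\paragraph{Porous sets and their rescalings.}
For $0<c<1$, let $\cO_c$ be the class of measurable sets $E$, modulo null sets, with the following property: every ball, of any radius $r$, contains a ball of radius $cr$ on which $\chi_E$ is almost everywhere constant. We say that $E$ has \emph{porous boundary} if it belongs to some $\cO_c$. Bounded Lipschitz domains, semialgebraic sets, quasidisks and the self-similar chains of \cite{Ruiz} all have porous boundary. Convergence of sets always means convergence of their indicator functions in $L^1_{\mathrm{loc}}$.

The view of $E$ at position $x$ and scale $t$ is
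\[
E_z:=\frac{E-x}{t},\qquad z=(x,t)\in\HH:=\R^d\times(0,\infty).
\]
We count views with the hyperbolic volume $d\mu(z):=t^{-d-1}\,dx\,dt$.

\paragraph{Main problem.}
We ask two questions. What is the essential spectrum of a general singular domain? When smooth domains $\Omega_\eps$ degenerate, how many eigenvalues do they have in a given spectral window as $\eps\to0$?

\subsection{Background and motivation}

The first question has been answered for one type of singularity at a time: planar corners \cite{PP,BZ}, rotationally symmetric conical points \cite{HP18}, wedges \cite{Pe}, and Lipschitz polyhedra in $\R^3$ \cite{LP}. Locally dilation-invariant Lipschitz boundaries were treated in $L^2(\Gamma)$ in \cite{CHPV}. Recently Ruiz \cite{Ruiz} treated self-similar chains of particles, which are not Lipschitz. Each of these works relies on a model geometry with an exact dilation symmetry.

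The second question matters because physical particles are never perfectly sharp. A rounded particle has discrete spectrum away from $0$, so the continuous spectrum of the ideal shape can only be observed as a crowding of eigenvalues. Ruiz found the rate and the density of this crowding for truncated chains, by means of a Szeg\H o theorem for block-Toeplitz operators. In his concluding remarks he proposed the corresponding problem for smooth domains approaching a corner or a cone.

Some information on rounded corners is available in the plane. Chesnel, Claeys and Nazarov \cite{CCN} showed that the transmission problem at a rounded corner oscillates on the scale $\log\eps$. The closest result to ours is that of Johansson and Viklund \cite{JV}. Using the Grunsky operator, they found the logarithmic divergence of a Fredholm determinant along the equipotentials of a piecewise analytic curve. For thin domains, the set filled by the eigenvalues in the limit was studied in \cite{AKLM}. The cube has been studied numerically in \cite{HP13}. We are not aware of any counting law for rounded cones or polyhedra.

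Several of the ideas below come from other fields. The description of an essential spectrum by limit operators, and its proof by slowly varying partitions of unity, are standard for band-dominated and Schr\"odinger operators \cite{RRS,LS,SW}. The principle that local statistics govern spectral measures is familiar from L\"uck's approximation theorem and from Benjamini--Schramm convergence \cite{Lu,BS}. Blow-ups at moving points are Furstenberg's microsets \cite{Fu}. Transplanting approximate eigenfunctions from one domain to another, which gives the easy inclusion in Theorem~\ref{thm:ess}, is also a known device; see \cite{BZ,AKLM} and compare \cite{LST}.

\subsection{Our approach and contributions}

We replace the symmetry of one particular domain by the covariance of $\cK_E$ under all translations and dilations. Calder\'on's reproducing formula gives
\[
\Tr f(\cK_\Omega)=\int_\HH F_f(\Omega_z)\,d\mu(z),
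\]
where $F_f$ is a continuous function of the shape, given in \eqref{eq:F}. This formula alone does not allow us to pass to limits, because the views in which $F_f$ is small occupy infinite volume. The key step is Theorem~\ref{thm:local}. It says that the views close to shapes with no spectrum near $\supp f$ carry only a small \emph{fraction} of the trace, uniformly over $\cO_c$. Four results follow.

\paragraph{Main result 1: The essential spectrum.}
Let $\Tan(\Omega)$ be the set of limits of $\Omega_{z_n}$ as $z_n$ leaves every compact subset of $\HH$. For every $\Omega$ with porous boundary,
\[
\sigma_\ess(\Omega)=\II\cap\overline{\bigcup_{E\in\Tan(\Omega)}\sigma(E)} .
\]
The same formula describes the limit of the spectra of a sequence of domains. See Theorem~\ref{thm:ess}.

\paragraph{Main result 2: A Szeg\H o theorem without symmetry.}
Let $\Omega_\eps\in\cO_c$. Suppose that the distribution of the views of $\Omega_\eps$, divided by a number $\omega(\eps)$, converges to a measure $m$ away from the shapes with no spectrum in an open set $J$. Then
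\[
\lim_{\eps\to0}\frac{\Tr f(\cK_{\Omega_\eps})}{\omega(\eps)}=\int F_f\,dm,\qquad f\in C_c(J).
\]
See Theorem~\ref{thm:szego}.

\paragraph{Main result 3: Every algebraic degeneration has a density of states.}
For any semialgebraic family of bounded $C^1$ domains, the limiting spectrum in $\II\setminus\{0\}$ splits into finitely many zones. In each zone the eigenvalue counting measure, divided by $\eps^{-a}|\log\eps|^b$, converges to a measure of full support. Here $a\ge0$ is rational and $b\ge0$ is an integer. No assumption is made on the singularities that form. See Theorem~\ref{thm:algebraic}.

\paragraph{Main result 4: Rounded corners, cones and polyhedra.}
In these cases we identify the zones, the rates and the densities. For example, let $0<\lambda<\frac14\le\lambda'<\frac12$. A square whose corners are rounded at scale $\eps$ has
\[
\Bigl(\frac8{\pi^2}\operatorname{arcosh}\frac1{4\lambda}+o(1)\Bigr)\log\frac1\eps
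\]
eigenvalues in $[\lambda,\lambda']$, whatever the profile of the rounding. For a cube rounded by balls of radius $\eps$, the count has order $\eps^{-1}$ in every window inside $[-\frac14,\frac14]\setminus\{0\}$. It has order $\log(1/\eps)$ on the rest of the spectrum of the octant, and it is bounded elsewhere. See Theorem~\ref{thm:rounded} and its corollaries.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} collects elementary properties of $\cK_E$, and Section~\ref{sec:porous} the two consequences of porosity that we use. Section~\ref{sec:local} proves the localisation theorem. Sections~\ref{sec:spectrum}--\ref{sec:rounded} derive the main results from it, and Section~\ref{sec:conclusion} discusses extensions. Appendix~\ref{app:trace} computes traces of direct integrals. Appendix~\ref{app:volume} states the results on semialgebraic volumes needed in Section~\ref{sec:algebraic}.

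\subsection{Notation and conventions}

\begin{itemize}
\item \textbf{Fourier analysis.} The Fourier transform is unitary, and $\phi(D)$ is the multiplier with symbol $\phi(\xi)$.
\item \textbf{Traces.} The trace of a non-negative operator is taken in $[0,\infty]$. Eigenvalues are counted with multiplicity.
\item \textbf{Measures.} Test functions are real. Vague convergence on a locally compact space $Y$ means convergence against every function in $C_c(Y)$.
\item \textbf{Flat sets.} A set is \emph{flat} if it is a half-space, $\emptyset$ or $\R^d$. A limit of flat sets is flat.
\item \textbf{Inequalities.} The constants implied by $\lesssim$ depend only on $c$ and $d$.
\end{itemize}

\section{Preliminaries: the operator of a measurable set}\label{sec:prelim}

\paragraph{Relation to the boundary operator.}
Let $\Omega$ be bounded and Lipschitz. Let $H_0^{-1/2}(\Gamma)$ consist of the densities with zero mean on the boundary of each component of $\Omega$. Equip it with the energy $\langle\varphi,-S\varphi\rangle$, where $S$ is the single layer potential \cite{McLean}. The map $\varphi\mapsto\nabla S\varphi$ is then an isometry onto a closed subspace of $\Ran P$. By the jump relations,
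\[
\int_\Omega\nabla S\varphi\cdot\nabla v=\bigl\langle(K_\Gamma^*-\tfrac12)\varphi,v\bigr\rangle
=\int_{\R^d}\nabla S(\tfrac12-K^*_\Gamma)\varphi\cdot\nabla v,\qquad v\in C_c^\infty(\R^d).
\]
Thus the isometry intertwines $K^*_\Gamma$ with $\cK_\Omega$. The orthogonal complement of its range in $\Ran P$ consists of the fields $\nabla v$ with $v$ constant on the boundary of each component. Multiplication by $\chi_\Omega$ preserves this complement. There, and on $\ker P$, the spectrum of $\cK_\Omega$ therefore lies in $\{\pm\frac12\}$. This proves the equivalence stated in Section~\ref{subsec:problem}.

\paragraph{Flat sets.}
If $E$ is flat then $\sigma(E)\subset\{0\}$. This is clear for $\emptyset$ and $\R^d$. For a half-space, every potential is an orthogonal sum of one supported in $E$, one supported in the complement, and one which is even and harmonic off $\partial E$. On their gradients $\cK_E$ acts as $-\frac12$, $\frac12$ and $0$, respectively.

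\paragraph{Covariance.}
The set $\HH$ is a group under $(x,t)(y,s):=(x+ty,ts)$, and $(E_z)_w=E_{zw}$. The measure $\mu$ is left invariant, and right translation by $(y,s)$ multiplies volumes by $s^{-d}$. The operators
\[
U_zu:=t^{-d/2}u\bigl((\cdot-x)/t\bigr),\qquad z=(x,t),
\]
form a unitary representation of $\HH$. They tend weakly to zero as $z$ leaves every compact set. They commute with $P$, so
\begin{equation}\label{eq:cov}
U_z^*\cK_EU_z=\cK_{E_z}.
\end{equation}

\paragraph{Continuity.}
If $E_n\to E$, the multiplication operators $\chi_{E_n}$ converge strongly to $\chi_E$. By polynomial approximation,
\begin{equation}\label{eq:strong}
f(\cK_{E_n})\to f(\cK_E)\quad\text{strongly, for every continuous }f.
\end{equation}
In particular, an open set that misses every $\sigma(E_n)$ also misses $\sigma(E)$.

\section{The space of porous shapes}\label{sec:porous}

\begin{lemma}[Compactness]\label{lem:compact}
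There is $\gamma=\gamma(c,d)\in(0,1]$ such that, for every $E\in\cO_c$ and every unit cube $Q$,
\begin{equation}\label{eq:holder}
\int_Q|\chi_E(y+h)-\chi_E(y)|\,dy\lesssim|h|^\gamma,\qquad |h|\le1 .
\end{equation}
The space $\cO_c$ is compact and metrisable, and $(E,z)\mapsto E_z$ is a continuous action of $\HH$ on it.
\end{lemma}

\begin{proof}
There is an integer $k=k(c,d)\ge2$ with the following property: whenever a cube is cut into $k^d$ congruent subcubes, $\chi_E$ is almost everywhere constant on one of them. After $n$ subdivisions of $Q$, the subcubes on which $\chi_E$ is not constant thus have total volume at most $(1-k^{-d})^n$. Choose $n$ with $k^{-2n-2}<|h|\le k^{-2n}$. The integrand in \eqref{eq:holder} vanishes almost everywhere, except in these subcubes and within distance $|h|$ of the boundary of a subcube. The integral is therefore at most $(1-k^{-d})^n+2dk^{-n}$, which gives \eqref{eq:holder}.

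By the Kolmogorov--Riesz criterion, $\cO_c$ is relatively compact in $L^1_{\mathrm{loc}}$. It is also closed. Indeed, if $E_n\to E$ and a ball of radius $r$ is given, the centres of the balls of radius $cr$ provided for $E_n$ converge along a subsequence, and $\chi_E$ is constant on the limiting ball. The assertion about the action is immediate.
\end{proof}

The next lemma says that multiplication by $\chi_E$ couples distant scales only weakly. It takes the place of the decay of the Toeplitz blocks in \cite{Ruiz}. It is a form of the known fact that such indicators are multipliers on Sobolev spaces of small order; compare \cite{FJ}.

\begin{lemma}[Decay across scales]\label{lem:scales}
For $E\in\cO_c$ and $\tau\in\R$ we have $\bigl\|[\,|D|^{i\tau},\chi_E]\bigr\|\lesssim|\tau|$.
\end{lemma}

\begin{proof}
Let $Q_j$ be the orthogonal projection onto the frequencies $2^j\le|\xi|<2^{j+1}$. We claim that
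\begin{equation}\label{eq:blocks}
\|Q_j\chi_EQ_k\|\lesssim2^{-\gamma|j-k|/2}.
\end{equation}
Taking adjoints and rescaling, we may assume $j\ge k=0$. Let $u=Q_0u$. Then $u=\rho*u$ for a fixed Schwartz function $\rho$, so $|u|^2\lesssim|\rho|*|u|^2$. Summing \eqref{eq:holder} over a grid of unit cubes gives
\[
\int|\chi_E(y+h)-\chi_E(y)|\,|u(y)|^2\,dy\lesssim|h|^\gamma\|u\|^2,\qquad|h|\le1.
\]
Also $\|u(\cdot+h)-u\|\le2|h|\,\|u\|$. Hence $w:=\chi_Eu$ satisfies
\[
\int|e^{ih\cdot\xi}-1|^2|\hat w(\xi)|^2\,d\xi=\|w(\cdot+h)-w\|^2\lesssim|h|^\gamma\|u\|^2 .
\]
The average of $|e^{ih\cdot\xi}-1|^2$ over $|h|\le2^{-j}$ is bounded below for $|\xi|\ge2^j$. This proves \eqref{eq:blocks}.

Subtracting the scalar $2^{ik\tau}$ from $|D|^{i\tau}$ does not change the commutator. Therefore
\[
\bigl\|Q_j[\,|D|^{i\tau},\chi_E]Q_k\bigr\|\le|\tau|\,(|j-k|+2)\,\|Q_j\chi_EQ_k\|,
\]
and the Schur test completes the proof.
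\end{proof}

\section{Localisation in position and scale}\label{sec:local}

\subsection{The trace formula}

Fix once and for all a real radial Schwartz function $\psi$ with $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$, normalised by $(2\pi)^d\int_0^\infty|\hat\psi(t\xi)|^2\,dt/t=1$ for $\xi\ne0$. Define $\Psi:L^2\to\C^d$ by $\Psi u:=\int u\psi$, and put $\Psi_z:=\Psi U_z^*$. Plancherel's theorem gives Calder\'on's identity
\begin{equation}\label{eq:calderon}
\int_\HH|\Psi_zu|^2\,d\mu(z)=\|u\|^2 .
\end{equation}
For continuous $f$ we define the \emph{local density}
\begin{equation}\label{eq:F}
F_f(E):=\Tr_{\C^d}\bigl(\Psi f(\cK_E)\Psi^*\bigr).
\end{equation}
By \eqref{eq:strong}, $F_f$ is continuous on $\cO_c$.

Let $f\ge0$, let $(e_j)$ be an orthonormal basis of $L^2$, and put $u_j:=f(\cK_\Omega)^{1/2}e_j$. By \eqref{eq:cov},
\begin{equation}\label{eq:uj}
\sum_j\|u_j\|^2=\Tr f(\cK_\Omega),\qquad\sum_j|\Psi_zu_j|^2=F_f(\Omega_z).
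\end{equation}
Summing \eqref{eq:calderon} over the $u_j$ therefore yields
\begin{equation}\label{eq:trace}
\Tr f(\cK_\Omega)=\int_\HH F_f(\Omega_z)\,d\mu(z).
\end{equation}

\subsection{Almost commuting windows}

We next construct a second resolution of the identity. Its windows are so wide that it almost commutes with every $\cK_E$.

\begin{lemma}\label{lem:window}
Let $h\in C([-\frac12,\frac12])$ and $\delta>0$. There are $\theta\in C_c^\infty(\R^d)$, $\phi\in C_c^\infty(\R^d\setminus\{0\})$ and $M>0$ such that the operators $A:=\theta\,\phi(D)$ and $A_z:=U_zAU_z^*$ have the following properties, for all $u\in L^2$ and all $E\in\cO_c$.
\begin{enumerate}
\item[(a)] $\int_\HH\|A_zu\|^2\,d\mu(z)=\|u\|^2$.
\item[(b)] $\int_\HH\|[h(\cK_E),A_z]u\|^2\,d\mu(z)\le\delta^2\|u\|^2$.
\item[(c)] $A=LB$, where $L$ is compact and $\int_\HH\|BU_z^*u\|^2\,d\mu(z)\le M^2\|u\|^2$.
\end{enumerate}
\end{lemma}

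\begin{proof}
We have $A_z=\theta_z\,\phi(tD)$ with $\theta_z:=\theta((\cdot-x)/t)$. For any $\theta$ and $\phi$ in the stated classes, integration in $x$ gives
\begin{equation}\label{eq:frame}
\int_\HH\|\theta_z\,\phi(tD)u\|^2\,d\mu=\|\theta\|_2^2\int_0^\infty\|\phi(tD)u\|^2\,\frac{dt}t\le C_{\theta,\phi}\|u\|^2 .
\end{equation}
Take $\|\theta\|_2=1$ and $\phi(\xi)=g(\log|\xi|)$, where $g\in C_c^\infty(\R)$ and $\|g\|_2=1$. Then (a) holds.

For (c), let $\tilde\theta\in C_c^\infty$ equal $1$ on $\supp\theta$. Put $L:=\tilde\theta(1-\Delta)^{-1}$ and $B:=(1-\Delta)A$. Then $L$ is compact and $A=LB$. By the Leibniz rule, $B$ is a finite sum of operators to which \eqref{eq:frame} applies.

For (b), define the seminorm
\[
N(T):=\sup_{\|u\|=1}\Bigl(\int_\HH\|[T,A_z]u\|^2\,d\mu\Bigr)^{1/2}.
\]
It satisfies $N(T)\le2\|T\|$ and $N(T_1T_2)\le\|T_1\|N(T_2)+N(T_1)\|T_2\|$. Approximating $h$ within $\delta/4$ by a polynomial, we get
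\[
N\bigl(h(\cK_E)\bigr)\le\delta/2+C_{h,\delta}\bigl(N(\chi_E)+N(P)\bigr),
\]
where $C_{h,\delta}$ does not depend on $\theta$, $g$ or $E$. It remains to make the last two seminorms small.

\smallskip\noindent\emph{The indicator.}
We have $[\chi_E,A_z]=\theta_z[\chi_E,\phi(tD)]$ and
\[
\phi(tD)=(2\pi)^{-1/2}\int_\R\hat g(\tau)\,t^{i\tau}|D|^{i\tau}\,d\tau .
\]
Integrate in $x$, apply Plancherel's theorem in $\log t$, and use Lemma~\ref{lem:scales}:
\[
\int_\HH\|[\chi_E,A_z]u\|^2\,d\mu=\int_\R|\hat g(\tau)|^2\,\bigl\|[\chi_E,|D|^{i\tau}]u\bigr\|^2d\tau\lesssim\|g'\|_2^2\,\|u\|^2 .
\]
By dilating $g$ we make $\|g'\|_2$ as small as we wish. We now fix $g$.

\smallskip\noindent\emph{The projection.}
We have $[P,A_z]u=[P,\theta_z]w$ with $w:=\phi(tD)u$. Plancherel's theorem in $x$ gives
\[
\int_{\R^d}\|[P,\theta_z]w\|^2\,\frac{dx}{t^d}
=\iint|\hat\theta(\eta)|^2\,\bigl|\bigl(P(\xi+\eta/t)-P(\xi)\bigr)\hat w(\xi)\bigr|^2\,d\eta\,d\xi .
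\]
The symbol is homogeneous of degree zero and Lipschitz on the sphere, so $\|P(\xi+\eta/t)-P(\xi)\|\lesssim|\eta|/|t\xi|$. Integrating against $dt/t$, we obtain
\[
N(P)^2\lesssim\|\nabla\theta\|_2^2\int_\R e^{-2s}|g(s)|^2\,ds .
\]
By dilating $\theta$ we make this as small as we wish. This does not affect the bound for $N(\chi_E)$.
\end{proof}

\subsection{The localisation theorem}

For an open set $J\subset\II$, let
\[
\cG_J:=\{E\in\cO_c:\ \sigma(E)\cap J=\emptyset\}
\]
be the set of shapes with a spectral gap at $J$. By \eqref{eq:cov} and \eqref{eq:strong}, it is closed and invariant under $\HH$.

\begin{theorem}[Localisation of the trace]\label{thm:local}
Let $J\subset\II$ be open, $0\le f\in C_c(J)$ and $0<\eta<1$. There is an open set $\cU\subset\cO_c$ containing $\cG_J$ such that, for every $\Omega\in\cO_c$,
\begin{equation}\label{eq:local}
(1-\eta)\Tr f(\cK_\Omega)\le\int_{\{z:\ \Omega_z\notin\cU\}}F_f(\Omega_z)\,d\mu(z).
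\end{equation}
Neither side is assumed to be finite.
\end{theorem}

\begin{proof}
Choose $h\in C_c(J)$ equal to $1$ on $\supp f$, and put $\delta:=\sqrt\eta/3$. Let $A=LB$ and $M$ be given by Lemma~\ref{lem:window}.

\smallskip\noindent\textbf{Step 1: the choice of $\cU$.}
Put
\[
\cU':=\{E\in\cO_c:\ \|h(\cK_E)L\|<\delta/M\}.
\]
This set contains $\cG_J$. It is open by \eqref{eq:strong}, since $L$ is compact.

For $\zeta=(y,s)\in\HH$ let $k(\zeta):=\|\Psi_\zeta A^*\|=\|\theta\,\phi(D)U_\zeta\psi\|_2$. Both $\phi$ and $\hat\psi$ are supported in annuli, so $k$ vanishes unless $s$ lies in a compact subset of $(0,\infty)$. It also decreases rapidly in $y$. Thus $k(\zeta)$ and $k(\zeta^{-1})$ are both $\mu$-integrable. Choose a compact set $Z\subset\HH$ such that $k_Z:=k\chi_{\HH\setminus Z}$ satisfies
\begin{equation}\label{eq:tail}
\int k_Z(\zeta)\,d\mu(\zeta)\le\delta,\qquad\int k_Z(\zeta^{-1})\,d\mu(\zeta)\le\delta .
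\end{equation}
Define
\[
\cU:=\{E\in\cO_c:\ E_{\zeta^{-1}}\in\cU'\ \text{for all }\zeta\in Z\}.
\]
This set is open because $Z$ is compact and the action is continuous. It contains $\cG_J$ because $\cG_J$ is invariant.

\smallskip\noindent\textbf{Step 2: localisation for the wide windows.}
Fix $\Omega\in\cO_c$ and put
\[
S':=\{w\in\HH:\Omega_w\in\cU'\},\qquad S:=\{z\in\HH:\Omega_z\in\cU\}.
\]
Let $u\in L^2$ satisfy $h(\cK_\Omega)u=u$. Then
\[
A_wu=h(\cK_\Omega)A_wu-[h(\cK_\Omega),A_w]u .
\]
For $w\in S'$, covariance gives
\[
\|h(\cK_\Omega)A_wu\|=\|h(\cK_{\Omega_w})LBU_w^*u\|\le\frac\delta M\|BU_w^*u\| .
\]
Parts (b) and (c) of Lemma~\ref{lem:window} now imply
\begin{equation}\label{eq:wide}
\Bigl(\int_{S'}\|A_wu\|^2\,d\mu(w)\Bigr)^{1/2}\le2\delta\|u\| .
\end{equation}

\smallskip\noindent\textbf{Step 3: return to the fixed window.}
By Lemma~\ref{lem:window}(a), the map $u\mapsto(A_wu)_w$ is an isometry into $L^2(\HH;L^2)$. Applying its adjoint, we can write $u=u'+u''$ with
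\[
u':=\int_{S'}A_w^*A_wu\,d\mu(w),\qquad u'':=\int_{\HH\setminus S'}A_w^*A_wu\,d\mu(w),
\]
the integrals being weak. By \eqref{eq:wide}, $\|u'\|\le2\delta\|u\|$.

If $z\in S$ and $w\notin S'$, then $\zeta:=w^{-1}z$ lies outside $Z$, because $(\Omega_z)_{\zeta^{-1}}=\Omega_w\notin\cU'$. Since $\|\Psi_zA_w^*\|=k(w^{-1}z)$, it follows that
\[
|\Psi_zu''|\le\int_\HH k_Z(w^{-1}z)\,\|A_wu\|\,d\mu(w),\qquad z\in S .
\]
By \eqref{eq:tail}, the left invariance of $\mu$ and the Schur test, the right-hand side has norm at most $\delta\|u\|$ in $L^2(\mu)$. Using \eqref{eq:calderon} for $u'$, we get $\int_S|\Psi_zu|^2\,d\mu\le9\delta^2\|u\|^2=\eta\|u\|^2$. Equivalently,
\[
(1-\eta)\|u\|^2\le\int_{\HH\setminus S}|\Psi_zu|^2\,d\mu(z).
\]
The vectors $u_j$ in \eqref{eq:uj} satisfy $h(\cK_\Omega)u_j=u_j$. Summing over them gives \eqref{eq:local}.
\end{proof}

\section{The essential spectrum and the density of states (main results 1 and 2)}\label{sec:spectrum}

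\subsection{Main result 1: the essential spectrum}

We call the elements of $\Tan(\Omega)$ the \emph{tangent sets} of $\Omega$. If $\Omega$ is bounded, every non-empty tangent set is a limit of $(\Omega-x_n)/t_n$ with $t_n\to0$. The centres $x_n$ are allowed to move.

\begin{theorem}[Essential and limiting spectrum]\label{thm:ess}\leavevmode
\begin{enumerate}
\item[(i)] For every $\Omega\in\cO_c$,
\[
\sigma_\ess(\Omega)=\II\cap\overline{\bigcup_{E\in\Tan(\Omega)}\sigma(E)} .
\]
\item[(ii)] Let $\Omega_n\in\cO_c$, and let $\mathcal T$ be the set of all subsequential limits of sequences $(\Omega_n)_{z_n}$ with $z_n\in\HH$. Then
\[
\bigl\{\lambda\in\II:\ \liminf_{n\to\infty}\dist(\lambda,\sigma(\Omega_n))=0\bigr\}=\II\cap\overline{\bigcup_{E\in\mathcal T}\sigma(E)} .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $\lambda\in\II\setminus\sigma_\ess(\Omega)$. Choose a continuous $f$ with $f(\lambda)\ne0$ and $f(\cK_\Omega)$ compact. Let $\Omega_{z_n}\to E$, with $z_n$ leaving every compact set. Since $U_{z_n}\to0$ weakly, $U_{z_n}^*f(\cK_\Omega)U_{z_n}\to0$ strongly. By \eqref{eq:cov} and \eqref{eq:strong}, $f(\cK_E)=0$. So the neighbourhood $\{f\neq0\}$ of $\lambda$ misses the spectrum of every tangent set.

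Conversely, let $J$ be the complement in $\II$ of the right-hand side, so that $\Tan(\Omega)\subset\cG_J$. Given $0\le f\in C_c(J)$, take $\cU$ from Theorem~\ref{thm:local} with $\eta=\frac12$. The set $\{z:\Omega_z\notin\cU\}$ is relatively compact in $\HH$. Otherwise Lemma~\ref{lem:compact} would produce a tangent set outside $\cU$. Since $F_f$ is bounded, \eqref{eq:local} gives $\Tr f(\cK_\Omega)<\infty$. As $f$ is arbitrary, $J$ contains no essential spectrum.

(ii) If an open set misses $\sigma(\Omega_n)$ for all large $n$, it misses $\sigma(E)$ for all $E\in\mathcal T$, by \eqref{eq:cov} and \eqref{eq:strong}. Conversely, let $J$ be the complement of the right-hand side, and take $f$ and $\cU$ as above. By compactness, for large $n$ we have $(\Omega_n)_z\in\cU$ for every $z$. Then \eqref{eq:local} gives $f(\cK_{\Omega_n})=0$.
\end{proof}

\begin{remark}
The tangent sets of a bounded $C^1$ domain are flat, so its spectrum in $\II\setminus\{0\}$ is discrete. For a polygon or polyhedron they are translates of its tangent cones, as in \cite{PP,LP}; the theorem needs neither $d\le3$ nor a Lipschitz boundary. For the chain $\bigcup_{j\ge0}r^j\Omega_0$ of \cite{Ruiz}, the non-flat tangent sets are the views of the two-sided chain $\bigcup_{j\in\mathbb Z}r^j\Omega_0$. At a peak $\{x_d>0,\ x'\in x_d^pD\}$, with $p>1$ and $D$ bounded and smooth, they are the views of the cylinder $D\times\R$. In this last example, blow-ups at fixed points would detect only flat sets.
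\end{remark}

\subsection{Main result 2: the Szeg\H o limit theorem}

\begin{definition}
The \emph{shape distribution} of $\Omega\in\cO_c$ is the image $m_\Omega$ of $\mu$ under $z\mapsto\Omega_z$. Thus $\int\Phi\,dm_\Omega=\int_\HH\Phi(\Omega_z)\,d\mu(z)$ for $\Phi\geq0$ on $\cO_c$.
\end{definition}

\begin{theorem}[Spectral asymptotics]\label{thm:szego}
Let $\Omega_\eps\in\cO_c$ and $\omega(\eps)>0$, where $\eps\to0$ through a sequence or an interval. Let $J\subset\II$ be open. Suppose that there is a Radon measure $m$ on $\cO_c\setminus\cG_J$ such that
\[
\frac1{\omega(\eps)}\int\Phi\,dm_{\Omega_\eps}\longrightarrow\int\Phi\,dm\qquad\text{for all }0\le\Phi\in C_c(\cO_c\setminus\cG_J).
\]
Then, for every $f\in C_c(J)$, the operator $f(\cK_{\Omega_\eps})$ is of trace class for small $\eps$, the function $F_f$ is $m$-integrable, and
\[
\lim_{\eps\to0}\frac{\Tr f(\cK_{\Omega_\eps})}{\omega(\eps)}=\int F_f\,dm .
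\]
\end{theorem}

\begin{proof}
We may assume $f\ge0$. Write $T_\eps:=\Tr f(\cK_{\Omega_\eps})/\omega(\eps)$. Let $\Phi\in C_c(\cO_c\setminus\cG_J)$ take values in $[0,1]$. By \eqref{eq:trace} and the hypothesis, $\liminf T_\eps\ge\int\Phi F_f\,dm$. Taking the supremum over $\Phi$ gives $\liminf T_\eps\ge\int F_f\,dm$.

Now fix $\eta$ and take $\cU$ from Theorem~\ref{thm:local}. The set $\cO_c\setminus\cU$ is compact and disjoint from $\cG_J$, so we can choose $\Phi$ as above with $\Phi=1$ on it. Then
\[
(1-\eta)\limsup T_\eps\le\int\Phi F_f\,dm\le\int F_f\,dm .
\]
The middle term is finite. Hence $\limsup T_\eps$ is finite, and so is $\int F_f\,dm$. Let $\eta\to0$.
\end{proof}

The positive functional $f\mapsto\int F_f\,dm$ is a Radon measure $\nu$ on $J$, which we call the \emph{density of states}. Write $\mathcal N_\eps(Y)$ for the rank of the spectral projection of $\cK_{\Omega_\eps}$ on $Y$. Approximating an indicator function from above and from below gives the counting form of the theorem.

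\begin{corollary}[Eigenvalue counting function]\label{cor:count}
If $[\lambda,\lambda']\subset J$ and neither endpoint is an atom of $\nu$, then $\mathcal N_\eps([\lambda,\lambda'])/\omega(\eps)\to\nu([\lambda,\lambda'])$.
\end{corollary}

\section{Asymptotics for algebraic degenerations (main result 3)}\label{sec:algebraic}

A family $(\Omega_\eps)_{0<\eps<\eps_0}$ is \emph{semialgebraic} if $\{(y,\eps):y\in\Omega_\eps\}$ is a finite Boolean combination of sets $\{p_i>0\}$, where the $p_i$ are polynomials in $(y,\eps)$. One example is the family of sublevel sets $\{p<\eps\}$ of a polynomial tending to $+\infty$ at infinity, whatever the singularities of $\{p=0\}$. Ellipsoids which collide or flatten at algebraic rates give further examples.

By a \emph{rate} we mean a function $\eps^{-a}|\log\eps|^b$, with $a\ge0$ rational and $b\ge0$ an integer. Rates are totally ordered by their growth as $\eps\to0$.

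\begin{theorem}[Algebraic degenerations]\label{thm:algebraic}
Let $(\Omega_\eps)$ be a semialgebraic family of bounded open sets with $C^1$ boundary in $\R^d$. There are rates $\omega_1\gg\dots\gg\omega_k=1$ and relatively closed subsets
\[
\{0\}=\Sigma_0\subset\Sigma_1\subset\dots\subset\Sigma_k
\]
of $\II$ with the following property. For each $j=1,\dots,k$, the measures $\mathcal N_\eps/\omega_j(\eps)$ converge vaguely on $\II\setminus\Sigma_{j-1}$, as $\eps\to0$, to a Radon measure $\nu_j$ whose support is exactly $\Sigma_j\setminus\Sigma_{j-1}$.
\end{theorem}

Thus a small interval around a point of $\Sigma_j\setminus\Sigma_{j-1}$ contains $(C+o(1))\,\omega_j(\eps)$ eigenvalues, with $C>0$, provided its endpoints avoid a countable set. A compact subset of $\II\setminus\Sigma_k$ contains no eigenvalue when $\eps$ is small.

\begin{proof}
\textbf{Step 1: a compact parameter space.}
Let $p_1,\dots,p_n$ be non-zero polynomials defining the family, of degree at most $\ell$. For small $\eps$, none of the polynomials $p_i(\cdot,\eps)$ vanishes identically. Let $\mathbb S$ be the Euclidean unit sphere in the space of polynomials of degree at most $\ell$ on $\R^d$, and put $X:=\mathbb S^n$. For $q\in X$, let $E(q)$ be the given Boolean combination of the sets $\{q_i>0\}$. The zero set of a non-zero polynomial is null, so $q\mapsto E(q)$ is continuous.

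The group $\HH$ acts continuously on $X$: the components of $q\cdot(x,t)$ are the polynomials $y\mapsto q_i(x+ty)$, normalised. We have $E(q\cdot z)=E(q)_z$. Moreover $\Omega_\eps=E(q_\eps)$, where the map $(\eps,z)\mapsto q_\eps\cdot z$ is semialgebraic.

For each $q$, the unit ball contains a closed ball on which no $q_i$ vanishes. The same ball serves all nearby points of $X$. By compactness, its radius can be bounded below by some $c>0$ independent of $q$. Using the action to pass to arbitrary balls, we conclude that $E(X)\subset\cO_c$.

\smallskip\noindent\textbf{Step 2: strata.}
For Borel $Y\subset X$ put $m_\eps(Y):=\mu\{z:q_\eps\cdot z\in Y\}$. This is the Lebesgue measure of
\[
\{(x,t,s):\ t>0,\ 0<s<t^{-d-1},\ q_\eps\cdot(x,t)\in Y\}.
\]
Apply Lemma~\ref{lem:volume} to the family of all open balls $Y$ of $X$. It provides finitely many rates $\omega_1\gg\dots\gg\omega_k$, and we may include $\omega_k=1$ among them. Each ball then has one of the following \emph{orders}:
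\begin{itemize}
\item order $0$, if $m_\eps(Y)=\infty$ for all small $\eps$;
\item order $j\in\{1,\dots,k\}$, if $m_\eps(Y)/\omega_j(\eps)$ has a finite positive limit;
\item order $k+1$, if $m_\eps(Y)\to0$.
\end{itemize}
For $0\le j\le k$, let $X_j$ be the set of $q$ such that every ball centred at $q$ has order at most $j$. These sets are closed and increase with $j$. They are invariant, since $w=(y,s)$ acts by a homeomorphism and $m_\eps(Y\cdot w)=s^{-d}m_\eps(Y)$. Define
\[
\Sigma_j:=\{0\}\cup\Bigl(\II\cap\overline{\bigcup_{q\in X_j}\sigma(E(q))}\Bigr).
\]

Let $q\in X_0$, and let $Y$ be a ball centred at $q$. For some $\eps$ we have $m_\eps(Y)=\infty$, so $\{z:q_\eps\cdot z\in Y\}$ is not relatively compact. Hence $\overline Y$ contains a point $q'$ with $E(q')\in\Tan(\Omega_\eps)$. This tangent set is flat, because $\Omega_\eps$ is bounded and $C^1$. Shrinking $Y$ shows that $E(q)$ is flat. Thus $\Sigma_0=\{0\}$.

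\smallskip\noindent\textbf{Step 3: convergence of the shape distributions.}
Fix $j\ge1$. A compact subset of $X\setminus X_{j-1}$ is covered by finitely many balls of order at least $j$. Its $m_\eps$-measure is therefore $O(\omega_j)$. If $Y$ is a semialgebraic subset of such a compact set, Lemma~\ref{lem:volume} applied to $Y$ alone shows that the bounded quantity $m_\eps(Y)/\omega_j(\eps)$ converges.

Every function in $C_c(X\setminus X_{j-1})$ is a uniform limit of semialgebraic step functions supported in a fixed compact subset of $X\setminus X_{j-1}$. Hence $m_\eps/\omega_j$ converges vaguely on $X\setminus X_{j-1}$ to a Radon measure $m^{(j)}$. By the definition of the orders, its support is $X_j\setminus X_{j-1}$.

\smallskip\noindent\textbf{Step 4: the density of states.}
Let $J:=\II\setminus\Sigma_{j-1}$, so that $E(X_{j-1})\subset\cG_J$. If $\Phi\in C_c(\cO_c\setminus\cG_J)$, then $\Phi\circ E\in C_c(X\setminus X_{j-1})$. Theorem~\ref{thm:szego} therefore applies and gives
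\[
\lim_{\eps\to0}\frac{\Tr f(\cK_{\Omega_\eps})}{\omega_j(\eps)}=\int F_f(E(q))\,dm^{(j)}(q)=:\int f\,d\nu_j,\qquad f\in C_c(J).
\]
Let $f\ge0$. The continuous function $F_f\circ E$ is non-negative and vanishes on $X_{j-1}$. The integral is thus zero exactly when $F_f\circ E$ vanishes on $X_j$. By \eqref{eq:trace} and the invariance of $X_j$, this means that $f(\cK_{E(q)})=0$ for all $q\in X_j$. That is equivalent to $f=0$ on $\Sigma_j$. Hence $\supp\nu_j=\Sigma_j\setminus\Sigma_{j-1}$.
\end{proof}

\section{Computable examples: rounded corners, cones and polyhedra (main result 4)}\label{sec:rounded}

\subsection{Geometry}

Let $\Omega$ be a bounded Lipschitz open set of one of the following two types. No algebraic structure is assumed in this section.

\paragraph{Conical points.}
Here $d\ge2$, and $\partial\Omega$ is $C^1$ outside a finite non-empty set $V$. Near each $v\in V$, the set $\Omega$ is the image of a cone $C_v$ with $C^1$ cross-section under a $C^1$ diffeomorphism. This map sends $0$ to $v$ and has derivative $I$ at $0$. For $d=2$ these are the curvilinear polygons. We put $\Xi:=V$.

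\paragraph{Polyhedra.}
Here $d=3$ and $\Omega$ is a polyhedron with vertex set $V$. We write $C_v$ for the tangent cone at a vertex $v$, and $W_e$ for the tangent wedge along an edge $e$. The edge has length $|e|$ and the wedge has opening $\alpha_e$. We let $\Xi$ be the union of the closed edges.

\begin{definition}\label{def:rounding}
A family of open sets $\Omega_\eps$ is a \emph{rounding} of $\Omega$ if the following hold for some $R\ge1$ and all small $\eps$.
\begin{enumerate}
\item[(R1)] $\Omega_\eps$ and $\Omega$ coincide outside the $R\eps$-neighbourhood of $\Xi$.
\item[(R2)] At every boundary point, $\Omega_\eps$ has an interior and an exterior tangent ball of radius $\eps/R$.
\item[(R3)] In the polyhedral case, each edge has a \emph{profile} $D_e\subset e^\perp\simeq\R^2$. This means that $(\Omega_\eps-x)/\eps$ converges to the cylinder $\widetilde W_e:=D_e\times\R$ whenever $\eps\to0$, $x\in e$ and $\dist(x,V)/\eps\to\infty$.
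\end{enumerate}
\end{definition}

For a convex polygon or polyhedron, the union of all balls of radius $\eps$ contained in $\Omega$ is a rounding.

All the sets of a rounding lie in one class $\cO_c$. Indeed, a ball of radius $r$ contains a ball of radius $c_0r$ which misses $\partial\Omega$. If $c_0r\ge2R\eps$, then by (R1) the indicator of $\Omega_\eps$ is constant on the concentric ball of half that radius. For smaller $r$, the tangent balls in (R2) give the required property.

By (R1), $\widetilde W_e$ agrees with $W_e$ outside a tube around its axis. So $W_e$ is a limit of dilates of $\widetilde W_e$, and $\sigma(W_e)\subset\sigma(\widetilde W_e)$ by \eqref{eq:strong}. We put
\[
\Sigma_\edge:=\{0\}\cup\bigcup_e\sigma(\widetilde W_e),
\]
with $\Sigma_\edge=\{0\}$ in the conical case.

\subsection{The symbols}

Let $\mathcal M$ be $S^{d-1}$ or $\R^2$, let $D\subset\mathcal M$ be measurable, and let $\ell>0$. Put
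\[
\mathfrak q_D(u,w):=\int_D\bigl(\nabla u\cdot\nabla\bar w+\ell\,u\bar w\bigr).
\]
Equip $H^1(\mathcal M)$ with the inner product $\mathfrak q_{\mathcal M}$. Let $\kappa(\mathcal M,D,\ell)$ be the self-adjoint operator representing the form $\frac12\mathfrak q_{\mathcal M}-\mathfrak q_D$. For $\xi\in\R\setminus\{0\}$, the \emph{vertex symbol} and the \emph{edge symbol} are
\[
\kappa_v(\xi):=\kappa\Bigl(S^{d-1},\,C_v\cap S^{d-1},\,\xi^2+\tfrac{(d-2)^2}4\Bigr),\qquad
\kappa_e(\xi):=\kappa(\R^2,D_e,\xi^2).
\]

\begin{lemma}\label{lem:symbol}
For $0\le f\in C_c(\II)$,
\begin{align}
\int_{\R^d}F_f(C_v-y)\,dy&=\frac1{2\pi}\int_\R\Tr f(\kappa_v(\xi))\,d\xi,\label{eq:vertexsymbol}\\
\int_0^\infty\!\!\int_{e^\perp}F_f\bigl((\widetilde W_e)_{(y,s)}\bigr)\,\frac{dy\,ds}{s^4}&=\frac1{2\pi}\int_\R\Tr f(\kappa_e(\xi))\,d\xi.\label{eq:edgesymbol}
\end{align}
These quantities vanish if and only if $f=0$ on $\sigma(C_v)$, respectively on $\sigma(\widetilde W_e)$.
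\end{lemma}

\begin{proof}
Since $f(\frac12)=0$, we may work on $\Ran P$. Points have zero capacity, so gradients of functions $u\in C_c^\infty(\R^d\setminus\{0\})$ are dense there. Write $u(r\vartheta)=r^{1-d/2}w(\log r,\vartheta)$, and let $\hat w(\xi,\cdot)$ be the Fourier transform of $w$ in its first variable. For the cone over $D\subset S^{d-1}$, the Dirichlet integral of $u$ equals
\[
\int_\R\int_D\Bigl(|\nabla_\vartheta\hat w|^2+\bigl(\xi^2+\tfrac{(d-2)^2}4\bigr)|\hat w|^2\Bigr)\,d\vartheta\,d\xi .
\]
The map
\[
\nabla u\longmapsto\bigl(\xi^2+\tfrac{(d-2)^2}4-\Delta_\vartheta\bigr)^{1/2}\hat w
\]
is therefore an isometry with dense range. It extends to a unitary map from $\Ran P$ onto $L^2(\R;L^2(S^{d-1}))$. It turns $U_{(0,e^\tau)}$ into multiplication by $e^{-i\tau\xi}$. It turns $\cK_{C_v}$ into a direct integral whose fibres are unitarily equivalent to $\kappa_v(\xi)$.

In the coordinates $z=(0,e^\tau)(y,1)$ we have $d\mu=d\tau\,dy$. Let $a_1,\dots,a_d$ be the standard basis of $\C^d$. By \eqref{eq:calderon}, the vectors $PU_{(y,1)}(\psi a_i)$ satisfy the hypothesis of Lemma~\ref{lem:direct}. That lemma gives \eqref{eq:vertexsymbol}.

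For \eqref{eq:edgesymbol}, use the Fourier transform along $e$ and the operator $(\xi^2-\Delta_{e^\perp})^{1/2}$. In the coordinates $z=(p,1)(y,s)$, with $p$ parallel to $e$, we have $d\mu=dp\,dy\,ds/s^4$, and the same argument applies.

Finally, a direct integral vanishes exactly when almost all its fibres do. This proves the last assertion.
\end{proof}

\subsection{The counting laws}

\begin{theorem}[Rounded singularities]\label{thm:rounded}
Let $\Omega_\eps$ be a rounding of $\Omega$, and let $\lambda_j^\eps$ be its Neumann--Poincar\'e eigenvalues.
\begin{enumerate}
\item[(i)] \emph{Edge law.} If $\Omega$ is a polyhedron and $f\in C_c(\II\setminus\{0\})$, then
\[
\lim_{\eps\to0}\ \eps\sum_jf(\lambda_j^\eps)=\sum_e\frac{|e|}{2\pi}\int_\R\Tr f(\kappa_e(\xi))\,d\xi .
\]
The limit is a Radon measure with support $\Sigma_\edge\setminus\{0\}$.
\item[(ii)] \emph{Vertex law.} For both types of domain, if $f\in C_c(\II\setminus\Sigma_\edge)$, then
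\[
\lim_{\eps\to0}\frac1{\log(1/\eps)}\sum_jf(\lambda_j^\eps)=\sum_{v\in V}\frac1{2\pi}\int_\R\Tr f(\kappa_v(\xi))\,d\xi .
\]
The limit is a Radon measure with support $\bigcup_v\sigma(C_v)\setminus\Sigma_\edge$. The right-hand side does not depend on the rounding.
\item[(iii)] On a compact subset of $\II$ disjoint from $\Sigma_\edge$ and from every $\sigma(C_v)$, the number of eigenvalues stays bounded as $\eps\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1: the possible limits.}
Let $\eps_n\to0$ and $(\Omega_{\eps_n})_{(x_n,t_n)}\to E$. After passing to a subsequence, one of the following cases occurs. In (b)--(d) we assume that $t_n$ and $\eps_n/t_n$ are bounded.
\begin{enumerate}
\item[(a)] $t_n/\eps_n\to0$ or $t_n\to\infty$. Then $E$ is flat, by (R2) or by the boundedness of $\Omega$.
\item[(b)] $\dist(x_n,\Xi)/t_n\to\infty$. By (R1), $E$ is also the limit of $\Omega_{(x_n,t_n)}$. The singular set escapes to infinity in these views, so $E$ is flat.
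\item[(c)] $\dist(x_n,\Xi)/t_n$ is bounded and $\dist(x_n,V)/t_n\to\infty$. This happens only for polyhedra. If $t_n/\eps_n$ is bounded, $E$ is a view of some $\widetilde W_e$, by (R3). If $t_n/\eps_n\to\infty$, $E$ is a translate of some $W_e$, by (R1). In both cases $\sigma(E)\subset\Sigma_\edge$.
\item[(d)] $\dist(x_n,V)/t_n$ is bounded. If moreover $t_n\to0$ and $t_n/\eps_n\to\infty$, then $E$ is a translate of some $C_v$, by (R1).
\end{enumerate}
For $Y\subset\R^d$ put
\[
Z_\eps(Y,M):=\{(x,t):\ \eps/M\le t\le M,\ \dist(x,Y)\le Mt\}.
\]
Let $J\subset\II\setminus\{0\}$ be open, and let $\cU\supset\cG_J$ be open. By (a), (b) and the compactness of $\cO_c$, there is $M$ such that, for all small $\eps$,
\begin{equation}\label{eq:where}
\{z:(\Omega_\eps)_z\notin\cU\}\subset Z_\eps(\Xi,M).
\end{equation}
If $J\cap\Sigma_\edge=\emptyset$, then (c) allows us to replace $\Xi$ by $V$ in \eqref{eq:where}.

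\smallskip\noindent\textbf{Step 2: proof of (ii).}
Let $J=\II\setminus\Sigma_\edge$ and $\Phi\in C_c(\cO_c\setminus\cG_J)$. Apply Step 1 with $\cU=\cO_c\setminus\supp\Phi$. The regions attached to different vertices overlap only where $t$ is bounded below, and this contributes $O(1)$. Substituting $x=v+ty$ and $t=\eps^s$, we find
\[
\frac1{\log(1/\eps)}\int\Phi\,dm_{\Omega_\eps}
=\sum_v\int_0^1\!\!\int_{|y|\le M}\Phi\Bigl(\frac{\Omega_\eps-v}{\eps^s}-y\Bigr)\,dy\,ds+o(1).
\]
For $0<s<1$ we have $(\Omega_\eps-v)/\eps^s\to C_v$. By dominated convergence the limit is $\sum_v\int_{|y|\le M}\Phi(C_v-y)\,dy$. Since $M$ can be increased at will, the restriction $|y|\le M$ can be dropped. Theorem~\ref{thm:szego} and Lemma~\ref{lem:symbol} give (ii).

\smallskip\noindent\textbf{Step 3: proof of (i).}
Now let $J=\II\setminus\{0\}$, and take $\Phi$ and $M$ as before. For any fixed $M'$, the set $Z_\eps(V,M')$ has volume $O(\log(1/\eps))$. If $M'$ is large, then outside this set $Z_\eps(\Xi,M)$ is the disjoint union over the edges of the tubes
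\[
\{(p+y,t):\ p\in e,\ y\in e^\perp,\ |y|\le Mt,\ \eps/M\le t\le M\}.
\]
Rescaling $y$ and $t$ by $\eps$, we obtain
\[
\eps\int\Phi\,dm_{\Omega_\eps}
=\sum_e\int_e\int_{1/M}^{M/\eps}\!\!\int_{|y|\le Ms}\Phi\Bigl(\Bigl(\frac{\Omega_\eps-p}\eps\Bigr)_{(y,s)}\Bigr)\frac{dy\,ds}{s^4}\,dp+o(1).
\]
The region $s\ge1/M$, $|y|\le Ms$ has finite measure for $dy\,ds/s^4$, since $y$ is two-dimensional. By (R3) and dominated convergence, and again increasing $M$, the limit is
\[
\sum_e|e|\int_0^\infty\!\!\int_{e^\perp}\Phi\bigl((\widetilde W_e)_{(y,s)}\bigr)\frac{dy\,ds}{s^4}.
\]
Theorem~\ref{thm:szego} and Lemma~\ref{lem:symbol} give (i).

\smallskip\noindent\textbf{Step 4: proof of (iii).}
Let $J$ be the complement in $\II$ of $\Sigma_\edge\cup\bigcup_v\sigma(C_v)$. Let $0\le f\in C_c(J)$, and take $\cU$ from Theorem~\ref{thm:local} with $\eta=\frac12$. By Step 1, including case (d), there are $M$ and $M'$ such that $\{z:(\Omega_\eps)_z\notin\cU\}$ lies in the part of $Z_\eps(V,M)$ where $t\le M'\eps$ or $t\ge1/M'$. This part has bounded volume. By \eqref{eq:local}, $\Tr f(\cK_{\Omega_\eps})$ is bounded.
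\end{proof}

\paragraph{Planar corners.}
For a sector of opening $\alpha\ne\pi$, an eigenfunction of $\kappa_v(\xi)$ with eigenvalue in $\II$ solves $w''=\xi^2w$ on each of the two arcs. The continuous functions of this kind form a two-dimensional space. It is spanned by one even and one odd function with respect to the bisector. For the even function, the ratio of the interior energy to the exterior energy is
\[
\tanh(\alpha\xi/2)\big/\tanh\bigl((2\pi-\alpha)\xi/2\bigr).
\]
For the odd function it is the reciprocal. The spectrum of $\kappa_v(\xi)$ in $\II$ therefore consists of the two simple eigenvalues $\pm\beta_\alpha(\xi)$, where
\[
\beta_\alpha(\xi):=\frac{\sinh(|\pi-\alpha|\xi)}{2\sinh(\pi\xi)} .
\]
On $(0,\infty)$ this function decreases strictly from $\beta_\alpha(0)=|\pi-\alpha|/2\pi$ to $0$. Let $\xi_\alpha(\lambda)$ be its inverse, extended by $0$ for $\lambda\ge\beta_\alpha(0)$. The limit measure in Theorem~\ref{thm:rounded}(ii) has no atoms, so Corollary~\ref{cor:count} gives the following.

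\begin{corollary}[Rounded polygons]\label{cor:polygon}
Let $\Omega_\eps$ be any rounding of a curvilinear polygon with angles $\alpha_v$. For $0<\lambda<\lambda'<\frac12$,
\[
\lim_{\eps\to0}\frac{\mathcal N_\eps([\lambda,\lambda'])}{\log(1/\eps)}=\frac1\pi\sum_v\bigl(\xi_{\alpha_v}(\lambda)-\xi_{\alpha_v}(\lambda')\bigr).
\]
The same limit holds for the window $[-\lambda',-\lambda]$.
\end{corollary}

For a right angle, $\beta_{\pi/2}(\xi)=1/(4\cosh(\pi\xi/2))$. This gives the formula for the square stated in the introduction.

\paragraph{Edges.}
The edge density depends on the profile. For convex profiles, however, its support depends only on the angle.

\begin{corollary}[The edge zone]\label{cor:convex}
The set $\sigma(\widetilde W_e)$ contains the interval $[-\beta_{\alpha_e}(0),\beta_{\alpha_e}(0)]$. If $D_e$ is convex with $C^{1,1}$ boundary, it equals this interval.
\end{corollary}

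\begin{proof}
Stretching the variable along $e$ preserves $\chi_{\widetilde W_e}$ and conjugates $P$ to the multiplier $P(\xi',\delta\xi_3)$. As $\delta\to0$, this converges strongly to the planar projection $P(\xi',0)$. As in \eqref{eq:strong}, it follows that $\sigma(\widetilde W_e)$ contains the planar spectrum $\sigma(D_e)$. The sector of opening $\alpha_e$ is a limit of dilates of $D_e$, so its spectrum lies in $\sigma(D_e)$. By the computation above, that spectrum is the stated interval.

Now let $D_e$ be convex. Let $w\in H^1(\R^2)$ be an eigenfunction of $\kappa_e(\xi)$, $\xi\neq0$, with eigenvalue $\lambda\in\II\setminus\{0\}$. Then $\Delta w=\xi^2w$ off $\partial D_e$, and
\[
(\tfrac12+\lambda)\,\partial_\nu w|_-+(\tfrac12-\lambda)\,\partial_\nu w|_+=0 .
\]
The trace $g\in L^2(\partial D_e)$ of $w$ is non-zero, by uniqueness for the Dirichlet problem. Combining Green's representation formulas from the two sides gives
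\[
\lambda g(x)=\frac1{2\pi}\int_{\partial D_e}b\bigl(|\xi|\,|x-y|\bigr)\frac{(y-x)\cdot\nu_y}{|x-y|^2}\,g(y)\,d\sigma(y).
\]
Here $b(s):=sK_1(s)\in(0,1]$, and $K_1$ is the modified Bessel function. The kernel is bounded and decays exponentially, so $g$ is bounded. By convexity, $(y-x)\cdot\nu_y/|x-y|^2$ is non-negative. Its integral is the angle under which $\partial D_e$ is seen from $x$, namely $\pi-\alpha_e$. Taking the supremum over $x$ gives $|\lambda|\le\beta_{\alpha_e}(0)$.

Let $0\le f\in C_c(\II)$ have support outside the stated interval. By Theorem~\ref{thm:rounded}(i), $f(\kappa_e(\xi))$ is compact for almost every $\xi$. Since $\kappa_e(\xi)$ has no eigenvalue in $\supp f$, this operator is zero. Lemma~\ref{lem:symbol} completes the proof.
\end{proof}

\paragraph{The rounded cube.}
Let $\Omega_\eps$ be the union of the balls of radius $\eps$ contained in a cube. By Corollary~\ref{cor:convex}, $\Sigma_\edge=[-\frac14,\frac14]$. We check that the vertex zone is not empty.

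Let $D\subset S^2$ be the cross-section of the octant, and let $D'$ be its complement. The set $D$ contains a cap whose angular radius has cosine $\sqrt{2/3}$. The torsion function of the complement of this cap has maximum $\log\bigl(2/(1-\sqrt{2/3})\bigr)<5/2$. Hence the first Dirichlet eigenvalue of $D'$ exceeds $2/5$.

Put $\ell=\xi^2+\frac14$. Let $w\in H^1(S^2)$ equal $1$ on $D$ and solve $\Delta w=\ell w$ in $D'$. On $D'$ we have $w=1-\ell(\ell-\Delta_{\mathrm{Dir}})^{-1}1$. Since $|D'|=7|D|$, it follows that
\[
\frac{\mathfrak q_{D'}(w,w)}{\mathfrak q_D(w,w)}=\frac1{|D|}\int_{D'}w\ \ge\ 7\cdot\frac{2/5}{2/5+\ell}>4\qquad\text{if }\xi^2<\tfrac1{20}.
\]
The Rayleigh quotient of $\kappa_v(\xi)$ at $w$ therefore exceeds $\frac12-\frac15=\frac3{10}$. Moreover, $w$ is orthogonal to $H_0^1(D')$, which is the eigenspace of $\frac12$. So the spectrum of the octant meets $(\frac3{10},\frac12)$, and the logarithmic regime does occur. The numerical computations of \cite{HP13} place the top of the spectrum of the cube near $0.347$ in our normalisation.

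\section{Concluding remarks}\label{sec:conclusion}

The proofs of Theorems~\ref{thm:local}, \ref{thm:ess} and~\ref{thm:szego} use only that $P(\xi)$ is an orthogonal projection on a finite-dimensional space, homogeneous of degree zero and Lipschitz on the sphere. They therefore hold for the variational operators of elastostatics and hydrostatics, two settings proposed in \cite{Ruiz}. For a positive definite elasticity tensor $\mathsf C$, let $P(\xi)$ project onto the matrices $\mathsf C^{1/2}(\xi\otimes a+a\otimes\xi)$. For the Stokes system, take $\mathsf C=I$ and require $a\cdot\xi=0$. Theorem~\ref{thm:algebraic} also holds, with $\{0\}$ replaced by the closure of the union of the spectra of half-spaces.

Our results concern the energy space, windows at a fixed distance from $\pm\frac12$, and the leading term of the count. The neighbourhood in Theorem~\ref{thm:local} is not explicit, and we obtain no remainder estimate. It would be interesting to know whether the remainder in Corollary~\ref{cor:polygon} is bounded, and whether the vertices of a polyhedron contribute a second term inside the edge zone. Finally, uniform porosity excludes the homogenisation limit, in which the rescaled indicator functions converge only weakly.

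\appendix
\numberwithin{theorem}{section}

\section{Traces of direct integrals}\label{app:trace}

\begin{lemma}\label{lem:direct}
Let $\mathfrak h$ be a separable Hilbert space and $(Y,dy)$ a $\sigma$-finite measure space. Let $(\varphi_y)_{y\in Y}$ be a measurable family in $L^2(\R;\mathfrak h)$ such that
\[
\int_Y\int_\R|\langle u,e^{-i\tau\xi}\varphi_y\rangle|^2\,d\tau\,dy=\|u\|^2,\qquad u\in L^2(\R;\mathfrak h).
\]
Then every bounded non-negative operator $T=\int^\oplus T(\xi)\,d\xi$ satisfies
\[
\int_Y\langle T\varphi_y,\varphi_y\rangle\,dy=\frac1{2\pi}\int_\R\Tr T(\xi)\,d\xi .
\]
\end{lemma}

\begin{proof}
For bounded $u\in L^2(\R;\mathfrak h)$, Plancherel's theorem in $\tau$ turns the hypothesis into
\[
\int_\R\|u(\xi)\|^2\,d\xi=2\pi\int_Y\int_\R|\langle u(\xi),\varphi_y(\xi)\rangle|^2\,d\xi\,dy .
\]
Take $u(\xi)=\chi_{[-n,n]}(\xi)\,T(\xi)^{1/2}e_j$, where $(e_j)$ is an orthonormal basis of $\mathfrak h$. Sum over $j$ and let $n\to\infty$.
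\end{proof}

\section{Volumes of semialgebraic families}\label{app:volume}

We use two published results on globally subanalytic sets and functions. This class contains the semialgebraic ones, and a globally subanalytic subset of $\R$ is a finite union of points and intervals.

\begin{theorem}[Comte--Lion--Rolin \cite{CLR}]\label{thm:CLR}
Let $(Y_p)$ be a globally subanalytic family of subsets of $\R^n$. The set of parameters $p$ for which $Y_p$ has finite volume is globally subanalytic. On this set the volume is a polynomial in $g_1,\dots,g_l,\log g_1,\dots,\log g_l$, for some positive globally subanalytic functions $g_i$ of $p$.
\end{theorem}

\begin{theorem}[Preparation theorem, Lion--Rolin \cite{LR}]\label{thm:LR}
The domain of a globally subanalytic function $g(p,\eps)$, $\eps\in\R$, can be split into finitely many globally subanalytic pieces whose fibres in $\eps$ are points or open intervals. On each piece of the second kind,
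\[
g=a(p)\,\varrho^{\,r}\,H\bigl(b(p),\,b'(p)\varrho^{1/N},\,b''(p)\varrho^{-1/N}\bigr),\qquad\varrho:=|\eps-\vartheta(p)|>0 .
\]
Here $N$ is a positive integer, $r\in N^{-1}\mathbb Z$, and $b$ is vector-valued. The argument of $H$ stays in a compact set, near which $H$ is analytic.
\end{theorem}

\begin{lemma}\label{lem:volume}
Let $(Y_{p,\eps})$ be a semialgebraic family of subsets of $\R^n$. There is a finite set of rates such that, for each $p$, one of the following holds as $\eps\to0$:
\begin{enumerate}
\item[(i)] $|Y_{p,\eps}|=\infty$ for all small $\eps$;
\item[(ii)] $|Y_{p,\eps}|/\omega(\eps)$ has a finite positive limit, for one of these rates $\omega$;
\item[(iii)] $|Y_{p,\eps}|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:CLR} with parameter $(p,\eps)$. Apply Theorem~\ref{thm:LR} to each of the resulting functions $g_i$, and let $N$ be a common denominator for the finitely many pieces. Fix $p$. The volume is either infinite for all small $\eps$ or finite for all small $\eps$. Assume the latter.

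For each $i$, the points $(p,\eps)$ with small $\eps$ lie in a single piece. If $\vartheta(p)\ne0$, then $g_i(p,\cdot)$ is analytic at $0$. If $\vartheta(p)=0$, then $b''(p)=0$, since the argument of $H$ is bounded. In both cases $g_i(p,\cdot)$ is a convergent Laurent series in $\eps^{1/N}$, with a pole whose order is bounded independently of $p$. Its logarithm is a multiple of $\log\eps$ plus a convergent power series in $\eps^{1/N}$.

The volume is therefore a polynomial in $|\log\eps|$ of bounded degree. Its coefficients are Laurent series in $\eps^{1/N}$ with poles of bounded order. The terms that do not tend to zero are multiples of rates from a finite list, independent of $p$. If one of them is present, the largest gives (ii). Otherwise (iii) holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKLM} K. Ando, H. Kang, S. Lee and Y. Miyanishi, \emph{Spectral structure of the Neumann--Poincar\'e operator on thin ellipsoids and flat domains}, arXiv:2110.04716.

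\bibitem{BS} I. Benjamini and O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001).

\bibitem{BZ} E. Bonnetier and H. Zhang, \emph{Characterization of the essential spectrum of the Neumann--Poincar\'e operator in 2D domains with corner via Weyl sequences}, Rev. Mat. Iberoam. 35 (2019).

\bibitem{CHPV} S. N. Chandler-Wilde, R. Hagger, K.-M. Perfekt and J. A. Virtanen, \emph{On the spectrum of the double-layer operator on locally-dilation-invariant Lipschitz domains}, Numer. Math. 153 (2023).

\bibitem{CCN} L. Chesnel, X. Claeys and S. A. Nazarov, \emph{A curious instability phenomenon for a rounded corner in presence of a negative material}, Asymptot. Anal. 88 (2014).

\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).

\bibitem{FJ} M. Frazier and B. Jawerth, \emph{A discrete transform and decompositions of distribution spaces}, J. Funct. Anal. 93 (1990).

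\bibitem{Fu} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).

\bibitem{HP13} J. Helsing and K.-M. Perfekt, \emph{On the polarizability and capacitance of the cube}, Appl. Comput. Harmon. Anal. 34 (2013).

\bibitem{HP18} J. Helsing and K.-M. Perfekt, \emph{The spectra of harmonic layer potential operators on domains with rotationally symmetric conical points}, J. Math. Pures Appl. 118 (2018).

\bibitem{JV} K. Johansson and F. Viklund, \emph{Coulomb gas and the Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.

\bibitem{KPS} D. Khavinson, M. Putinar and H. S. Shapiro, \emph{Poincar\'e's variational problem in potential theory}, Arch. Ration. Mech. Anal. 185 (2007).

\bibitem{LS} Y. Last and B. Simon, \emph{The essential spectrum of Schr\"odinger, Jacobi, and CMV operators}, J. Anal. Math. 98 (2006).

\bibitem{LP} M. de Le\'on-Contreras and K.-M. Perfekt, \emph{The quasi-static plasmonic problem for polyhedra}, Math. Ann. 387 (2023).

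\bibitem{LR} J.-M. Lion and J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier 47 (1997).

\bibitem{LST} \emph{Local spectral transfer for the Neumann--Poincar\'e operator}, preprint, arXiv:2612.50615.

\bibitem{Lu} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

\bibitem{McLean} W. McLean, \emph{Strongly Elliptic Systems and Boundary Integral Equations}, Cambridge University Press, 2000.

\bibitem{Pe} K.-M. Perfekt, \emph{The transmission problem on a three-dimensional wedge}, Arch. Ration. Mech. Anal. 231 (2019).

\bibitem{PP} K.-M. Perfekt and M. Putinar, \emph{The essential spectrum of the Neumann--Poincar\'e operator on a domain with corners}, Arch. Ration. Mech. Anal. 223 (2017).

\bibitem{RRS} V. Rabinovich, S. Roch and B. Silbermann, \emph{Limit Operators and Their Applications in Operator Theory}, Birkh\"auser, 2004.

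\bibitem{Ruiz} M. Ruiz, \emph{A block-Toeplitz approach to the spectrum of the Neumann--Poincar\'e operator on self-similar chains}, arXiv:2608.30991.

\bibitem{SW} J. \v Spakula and R. Willett, \emph{A metric approach to limit operators}, Trans. Amer. Math. Soc. 369 (2017).

\end{thebibliography}

\end{document}
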